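# Global regularity for the non-cutoff Boltzmann equation with large planar data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spatially inhomogeneous Boltzmann equation without angular cutoff has global smooth solutions for periodic data of any size depending on one space variable. The kernel is $|v-v_*|\,b(\theta)$ with $b\asymp\theta^{-2-2s}$ and $0<s<1/2$. Bounded data with polynomial decay, which may contain vacuum, give solutions that become smooth at once, stay smooth uniformly in time and converge to a Maxwellian. No bound on the hydrodynamic fields is assumed.

## 1. Introduction

The subject of this paper is the Boltzmann equation for a gas whose state depends on one space variable:
$$Xf:=\partial_tf+v_1\partial_xf=Q(f,f),\qquad f|_{t=0}=f_0\ge0,\qquad (t,x,v)\in\mathbb R_+\times\mathbb T\times\mathbb R^3, \tag{1.1}$$
where $\mathbb T=\mathbb R/\mathbb Z$ and
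$$Q(f,g)(v)=\int_{\mathbb R^3}\int_{\mathbb S^2}|v-v_*|\,b(\theta)\,\big[f(v_*')g(v')-f(v_*)g(v)\big]\,d\sigma\,dv_* .$$
Here $v',v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. We assume throughout that
$$b(\theta)\asymp\theta^{-2-2s}\quad\text{on }(0,\pi],\qquad 0<s<\tfrac12 . \tag{1.2}$$
Thus the kernel is the usual non-cutoff kernel $|v-v_*|^\gamma b(\theta)$ with $\gamma=1$.

Because of the singularity (1.2), $Q$ acts like a fractional Laplacian in $v$. Chen, Li and Xu [CLX1] proved Gevrey regularity for the corresponding linear model, motivated by the lack of a general smoothing theorem for the inhomogeneous Boltzmann equation. Near a Maxwellian such theorems are now known: see [GS, AMUXY] for global smooth solutions and [DLL, CLX2] for their Gevrey regularity.

For large data, Alexandre and Villani [AV] constructed renormalized solutions with a defect measure, but the regularity theory is conditional. Imbert and Silvestre [IS] obtained $C^\infty$ estimates assuming that the mass, energy and entropy densities stay bounded and that vacuum does not appear. The main remaining question is whether these assumptions hold. In three space dimensions the density can blow up when $\gamma>\sqrt3$, for the Landau equation [BCG] and for the cutoff Boltzmann equation [JSW]. Global smooth solutions are known for the Landau–Fermi–Dirac equation [GH], where the exclusion principle bounds $f$.

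In one space dimension, weak solutions for large data go back to Arkeryd [A] and Cercignani [C1]. Cercignani also treated Maxwell molecules without cutoff [C2]. Biryuk, Craig and Panferov [BCP] and Wynter [W] obtained strong solutions for bounded kernels truncated at small relative speed. The work closest to ours is the recent paper of Zhu [Z], who proves pointwise bounds on finite time intervals, and global well-posedness, for hard spheres. All these results on strong solutions require an integrable $b$, for which there is no smoothing.

Let $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|f\|_k=\|\langle v\rangle^kf\|_{L^\infty}$. Let $\mathcal S$ be the space of smooth functions on $\mathbb T\times\mathbb R^3$ with $\|\partial^\beta f\|_k<\infty$ for all $\beta,k$. A *regular solution* on a time interval $J$ is a nonnegative solution in $C^\infty(J;\mathcal S)$. Our first result excludes blow-up.

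**Theorem 1.1.** *For every nonnegative $f_0\in\mathcal S$, problem (1.1) has a unique regular solution on $[0,\infty)$.*

To our knowledge this is the first unconditional global regularity theorem for the inhomogeneous non-cutoff Boltzmann equation with data of arbitrary size. The second result is the smoothing effect.

**Theorem 1.2.** *There is $k_0$, depending only on $b$, with the following property. Let $f_0\ge0$ be measurable, with*
$$\|f_0\|_{k_0}\le R,\qquad \iint f_0\,dx\,dv\ge 1/R. \tag{1.3}$$
*Then there is a regular solution $f$ on $(0,\infty)$ such that $f(t)\to f_0$ in $L^1$ as $t\to0$. For all $\tau>0$, $k$ and $\beta$,*
$$\sup_{t>0}\|f(t)\|_{k_0}\le C,\qquad \inf_{t\ge\tau,\;x}\int f\,dv\ge c_\tau>0,\qquad \sup_{t\ge\tau}\|\partial_{t,x,v}^\beta f(t)\|_k\le C_{\tau,k,\beta}, \tag{1.4}$$
*where the constants depend on $f_0$ only through $R$. As $t\to\infty$, $f(t)$ converges in $\mathcal S$, faster than any power of $1/t$, to the Maxwellian with the mass, momentum and energy of $f_0$.*

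**Remark 1.1.** For the kernel $|v-v_*|^\gamma b$, the symmetry $f\mapsto \lambda_1\lambda_2^{3+\gamma}f(\lambda_1t,\lambda_1\lambda_2x,\lambda_2v)$ multiplies the mass per period by $\lambda_2^{\gamma-1}$. So the mass is critical for $\gamma=1$, and the proof relies on this. We do not treat $\gamma\ne1$ (in particular inverse power laws), $s\ge1/2$, Gevrey regularity, or uniqueness for rough data.

The proof bounds the growth of $f$ by the rate at which particles pass each other in $x$. Up to errors, this rate is the derivative along $X$ of a small potential. Such potentials come from Glimm [G], Tartar [T] and Bony [B], and their combination with entropy dissipation from Cercignani [C1]. For wide-angle collisions, which behave like those of hard spheres, we claim no priority over [Z].

Without cutoff the gain and loss terms are infinite, so they cannot be integrated separately along characteristics. We use the potential as a weight instead, and must then control its commutator with the fractional diffusion. This is done by a Hardy inequality whose constant does not depend on $f$. It yields an $L^2$ bound, which makes the weight regular enough for a maximum principle of the type used in [S, IMS, GHS].

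Section 2 contains the estimates on $Q$, and Section 3 constructs the weight. Sections 4 and 5 give upper and lower bounds. Section 6 combines them with [IS] to prove the theorems.

## 2. Estimates on the collision operator

Constants $C_b,c_b$ depend only on $b$, and $C_k$ only on $b$ and $k$. In this section $f\ge0$ is a Schwartz function of $v$.

The operator $Q(f,f)$ is unchanged if $b$ is replaced by $(b(\theta)+b(\pi-\theta))\mathbf 1_{\theta\le\pi/2}$, and we make this replacement. We write $g'=g(v')$, $g_*=g(v_*)$ and
$$u=v'_*,\qquad y=u-v,\qquad z=v'-v,\qquad r=|z|/|y|=\tan(\theta/2)\in(0,1].$$
Then $y\perp z$ and $v_*=v+y+z$. For fixed $v$, Carleman's representation reads
$$d\varpi:=|v-v_*|\,b\,d\sigma\,dv_*=\kappa(r)\,\delta_0(y\cdot z)\,dy\,dz,\qquad \kappa(r)=4b(\theta)\asymp r^{-2-2s}.$$
The measure $d\varpi\,dv$ is invariant when $(v,v',u,v_*)$ is replaced by $(v',v,v_*,u)$ or by $(u,v_*,v,v')$. We call this *symmetry*. Double integrals over collisions are always taken with respect to $d\varpi\,dv$.

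Put $I(\psi)=2\pi\int_0^1\psi(r)\kappa(r)\,r\,dr$ and $\nu[\varphi](v)=\int|v-w|\varphi(w)\,dw$. Polar coordinates give
$$\begin{gathered}\int\psi(r)\varphi(u)\,d\varpi=I(\psi)\,\nu[\varphi],\qquad \int\psi(r)\varphi'\,d\varpi=I(r^{-4}\psi)\,\nu[\varphi],\\ \int\psi(r)\varphi_*\,d\varpi=I\big((1+r^2)^{-2}\psi\big)\,\nu[\varphi].\end{gathered}\tag{2.1}$$
Note that $I(1)=\infty$, while $I(r^\alpha)<\infty$ for $\alpha>2s$. Differences of divergent integrals are understood by first removing small $r$. With $\nu=\nu[f]$ and $S=I(1-(1+r^2)^{-2})$, we obtain the cancellation formula of [ADVW] in the form
$$Q(f,g)=\int f(u)\big[g'-(1+r^2)^{-2}g\big]d\varpi=\int f(u)(g'-g)\,d\varpi+S\nu g. \tag{2.2}$$

Let $\nu_s(v)=\int|v-w|^{1+2s}f(w)\,dw$. Since $I(\min(1,tr))\le C_bt^{2s}$ for all $t>0$,
$$\int f(u)\min(1,|z|/d)\,d\varpi\le C_b\,d^{-2s}\nu_s\qquad(d>0). \tag{2.3}$$
Finally, set
$$\mathcal E(G)=\iint f(u)(G'-G)^2,\qquad \mathcal E_1(G)=\mathcal E(G)+\int\nu G^2dv,\qquad \vartheta_\xi=\min\Big(1,\frac{|z|}{|v-\xi|}\Big).$$

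The following Hardy inequality needs no upper or lower bound on $f$. Its proof adapts an argument of Dyda [D].

**Lemma 2.1.** *For every $\xi\in\mathbb R^3$ and every $G$,*
$$\int\frac{\nu_s\,G^2}{|v-\xi|^{2s}}\,dv+\iint f(u)\,\vartheta_\xi\,(G^2+G'^2)\le C_b\,\mathcal E_1(G).$$

*Proof.* By (2.3) and $G'^2\le2G^2+2(G'-G)^2$, it is enough to bound the first term. By linearity in $f$ and translation we may freeze $u=0$. The claim becomes
$$\int\frac{|v|^{1+2s}G^2}{|v-\xi|^{2s}}\,dv\le C\Big(E+\int|v|G^2dv\Big),$$
where
$$E=\iint\kappa\Big(\frac{|z|}{|v|}\Big)\big(G(v+z)-G(v)\big)^2\delta_0(v\cdot z)\,dz\,dv.$$
The case $\xi=0$ is trivial, so by scaling we take $|\xi|=1$.

Let $\Lambda\ge4$, $\varrho_j=\Lambda^{-j}$ and $a_j=\int_{B(\xi,\varrho_j)}G^2$. For $j\ge2$, integrate
$$G(v)^2\le2\big(G(v+z)-G(v)\big)^2+2G(v+z)^2$$
against $\delta_0(v\cdot z)\,dz\,dv$ over the set where $v\in B(\xi,\varrho_j)$ and $\varrho_{j-1}/4<|z|\le\varrho_{j-1}/2$. These sets are disjoint, so their contributions $E_j$ to $E$ satisfy $\sum E_j\le E$.

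In the last term, $v'=v+z$ lies in $B(\xi,\varrho_{j-1})$. For fixed $v'$, the measure in $v$ is $|v'|^{-1}$ times area on the sphere with diameter $[0,v']$. It gives $B(\xi,\varrho_j)$ a mass at most $C\varrho_j^2$. Hence
$$\varrho_{j-1}^2a_j\le C\varrho_{j-1}^{2+2s}E_j+C\varrho_j^2a_{j-1},$$
with $C$ independent of $\Lambda$. Equivalently,
$$\Lambda^{2sj}a_j\le C\Lambda^{2s}E_j+C\Lambda^{2s-2}\,\Lambda^{2s(j-1)}a_{j-1}.$$
Choosing $\Lambda$ large and summing, we get $\sum_{j\ge1}\Lambda^{2sj}a_j\le C(E+a_1)$. This controls the integral over $B(\xi,\varrho_1)$. Outside this ball, $|v|\le C|v-\xi|$. ∎

Next we introduce the entropy dissipation and the collision rate:
$$D=\frac14\iint\big(f'f(u)-ff_*\big)\log\frac{f'f(u)}{ff_*},\qquad N=\int\nu f\,dv .$$
We have $D\ge\iint\big(\sqrt{f'f(u)}-\sqrt{ff_*}\big)^2$.

**Lemma 2.2.** *Let $\phi$ be bounded, and suppose that for some $\xi$*
$$|\phi'-\phi|\le\vartheta_\xi+\vartheta_0+\min\big(1,|\log(f'/f)|\big),$$
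*with the convention $\log(0/0)=0$. Then $\big|\int\phi\,Q(f,f)\,dv\big|\le C_b\sqrt{D(D+N)}$.*

*Proof.* As in [ADVW], symmetry gives $D=\iint ff_*\log(f/f')$. Since $f\log(f/f')\ge(\sqrt f-\sqrt{f'})^2+f-f'$, (2.1) yields $\mathcal E(\sqrt f)\le D+SN$. By symmetry and the Cauchy–Schwarz inequality,
$$\Big|\int\phi\,Q(f,f)\,dv\Big|=\frac12\Big|\iint\big(ff_*-f'f(u)\big)(\phi'-\phi)\Big|\le D^{1/2}\Big(\iint f(u)f'(\phi'-\phi)^2\Big)^{1/2}.$$
The last integral is at most $C_b\mathcal E_1(\sqrt f)$, by Lemma 2.1 and the inequality $f'\min(1,|\log(f'/f)|)^2\le C(\sqrt{f'}-\sqrt f)^2$. ∎

The last lemma concerns the weight $m=\langle v\rangle^k$, $k\ge7$. Put $q_k(r)=1-(1+r^2)^{-k/2}$. Then $I(q_k)$ increases to $\infty$ with $k$. For small $\lambda>0$ let
$$\Omega_1=\{\langle u\rangle\le\lambda\langle v\rangle\},\qquad\Omega_2=\{\langle v'\rangle\le\lambda\langle v\rangle\},\qquad\Omega_3=(\Omega_1\cup\Omega_2)^c.$$
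These sets are disjoint, because $\langle v\rangle^2\le\langle u\rangle^2+\langle v'\rangle^2$.

**Lemma 2.3.** *One can fix $\lambda=\lambda(k)$ so that:*

1. *on $\Omega_1$, $|y|\le2\langle v\rangle$ and $m/m'\le1-q_k+r$;*
2. *on $\Omega_2$, $|z|>1$, $\langle u\rangle\ge\langle v\rangle$ and $m/m(u)\le2r^6$;*
3. *outside $\Omega_2$, $|m/m'-1|\le C_k\min(1,|z|/\langle v\rangle)$;*
4. *outside $\Omega_1$, $|y|+\langle v\rangle+\langle v'\rangle\le C_k\langle u\rangle$.*

*Proof.* We have $\langle v'\rangle^2=\langle v\rangle^2+2u\cdot z+|z|^2$. On $\Omega_1$, $\big||y|-\langle v\rangle\big|\le\lambda\langle v\rangle$, so $\langle v'\rangle^2\ge(1+r^2-5\lambda r)\langle v\rangle^2$. This gives (1) for small $\lambda$.

On $\Omega_2$, $|z|\ge(1-\lambda)\langle v\rangle>1$ and $|u-v'|=|z|\sqrt{1+r^{-2}}$. So $\langle u\rangle\ge(1-2\lambda)\sqrt{1+r^{-2}}\,\langle v\rangle$, which gives (2).

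Items (3) and (4) follow from $|\langle v'\rangle-\langle v\rangle|\le|z|\le|y|\le\langle v\rangle+\langle u\rangle$. ∎

## 3. Interaction potentials

In Sections 3 and 4, $f$ is a regular solution on $[0,T]$ whose datum satisfies (1.3), with $k_0\ge10$ to be fixed later. Constants may depend on $R$, but never on $T$.

The conservation laws and the H-theorem give
$$\sup_t\iint f\big(\langle v\rangle^2+|\log f|\big)\,dx\,dv+\int_0^T\!\!\int_{\mathbb T} D\,dx\,dt\le C. \tag{3.1}$$
(If $f$ has zeros, multiply the equation by $\log(f+\delta)$ and use Fatou's lemma.) In particular, the functions $f(t)$ are uniformly integrable.

Define
$$a(w)=\frac{w_1}{|w|},\qquad p(w)=w_1a(w)=|w|\,a(w)^2,\qquad\mu[h](v)=\int p(v-w)h(w)\,dw .$$
The quantity $\mu[h]$ measures how often a particle of velocity $v$ passes the particles described by $h$. We have $0\le\mu[f]\le\nu$, $|\nabla p|\le2$ and
$$|a(v'-\xi)-a(v-\xi)|\le2\vartheta_\xi. \tag{3.2}$$

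**Proposition 3.1.** *Let $k\ge7$, $K\ge1$ and $0<\eta\le1/4$. There are a constant $\ell$ and functions $h(t,x,v)$, $A(t,x,v)$, $\zeta(t)$ with the following properties.*

1. *$0\le h\le f$ and $f-h\le\ell\langle v\rangle^{-2k}$.*
2. *$A$ is of class $C^1$ and has the form $A=A_0(t,x)+\int a(v-w)\Gamma(t,x,w)\,dw$, where*
$$|A_0|+\int\langle w\rangle|\Gamma|\,dw\le\eta,\qquad|\Gamma(t,x,w)|\le K\int_{\mathbb T}f(t,\tilde x,w)\,d\tilde x .$$
3. *$XA\le-K\mu[h]+\eta\nu+\zeta(t)$, and $\int_{t_1}^{t_2}\zeta\,dt\le C-c(t_2-t_1)$ for $0\le t_1\le t_2\le T$.*

*The positive constants $\ell,C,c$ depend only on $b,R,k,K,\eta$.*

The proof needs a bound on the number of collisions. For $0<\varrho\le1/2$, let $\Sigma_\varrho$ be the periodic function equal to $\frac12\operatorname{sgn}(x)(1-|x|/\varrho)_+$ for $|x|\le1/2$. Then
$$\partial_x\Sigma_\varrho=\delta_0-\frac1{2\varrho}\mathbf 1_{|x|<\varrho}.$$

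**Lemma 3.2.** *For $0\le t_1\le t_2\le T$, we have $\int_{t_1}^{t_2}\int_{\mathbb T}N\,dx\,dt\le C(1+t_2-t_1)$.*

*Proof.* Since $a(v'-u)=\sigma_1$,
$$N\le C_b\iint_{r\ge1/2}a(v'-u)^2ff_*.$$
Insert $ff_*\le2f'f(u)+2\big(\sqrt{f'f(u)}-\sqrt{ff_*}\big)^2$ and use symmetry. This gives
$$N\le C_b\int f\mu[f]\,dv+C_bD. \tag{3.3}$$

Consider the bounded functional
$$\mathcal G(t)=\int\Sigma_\varrho(x-\tilde x)\,a(v-w)\,f(t,x,v)f(t,\tilde x,w)\,dx\,d\tilde x\,dv\,dw .$$
When we differentiate it, the transport terms give $\iint f\mu[f]\,dx\,dv+O(1/\varrho)$. By (3.2) and Lemma 2.2, the collision terms are bounded by
$$C_b\,M_\varrho\int_{\mathbb T}(D+N)\,dx,\qquad M_\varrho=\sup_{t,\tilde x}\int_{|x-\tilde x|<\varrho}\int f\,dv\,dx.$$
Therefore, by (3.3) and (3.1),
$$\int_{t_1}^{t_2}\!\!\int N\,dx\,dt\le C+\frac C\varrho(t_2-t_1)+C_bM_\varrho\int_{t_1}^{t_2}\!\!\int N\,dx\,dt .$$
By uniform integrability we can fix $\varrho$ with $C_bM_\varrho\le1/2$. ∎

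*Proof of Proposition 3.1.* Put $e(t)=\int_{\mathbb T}\sqrt{D(D+N)}\,dx$. By (3.1) and Lemma 3.2,
$$\int_{t_1}^{t_2}e\,dt\le C(1+t_2-t_1)^{1/2}. \tag{3.4}$$

**Step 1.** Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. Set
$$h=\int_0^f\chi\big(\langle v\rangle^{2k}\varsigma/\ell\big)\,d\varsigma .$$
Then (1) holds, and $Xh=\chi(\langle v\rangle^{2k}f/\ell)\,Q(f,f)$.

The function $\chi\circ\exp$ is bounded and Lipschitz, and $\min\big(1,\big|\log(\langle v'\rangle/\langle v\rangle)\big|\big)\le2\vartheta_0$. Hence Lemma 2.2 gives
$$\sup_\xi\Big|\int a(v-\xi)\,Xh\,dv\Big|+\sup_\xi\Big|\int a(v-\xi)\,Xf\,dv\Big|\le C_k\sqrt{D(D+N)}. \tag{3.5}$$
Moreover, $h$ vanishes unless $f\ge\frac\ell2\langle v\rangle^{-2k}$. By (3.1), $\epsilon_\ell:=\sup_t\iint\langle v\rangle h\,dx\,dv$ tends to $0$ as $\ell\to\infty$, at a rate depending only on $R$ and $k$.

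**Step 2.** Let $\Sigma=\Sigma_{1/2}$, and let $*$ denote convolution in $x$. For any $g(t,x,w)$,
$$(\partial_t+v_1\partial_x)(\Sigma*g)=\Sigma*(\partial_tg+w_1\partial_xg)+(v_1-w_1)\Big(g-\int_{\mathbb T}g\,dx\Big). \tag{3.6}$$
Set $\Gamma=\Sigma*(\eta_1f-Kh)$ with $0<\eta_1<1$. By (3.5) and (3.6),
$$X\!\int a(v-w)\Gamma\,dw\le-K\mu[h]+\eta_1\nu+\int_{\mathbb T}\mu[Kh-\eta_1f]\,dx+Ce .$$
Let $M$ be the total mass, and suppose that $K\epsilon_\ell\le\eta_1M$. Since $|p(v-w)-p(v)|\le2|w|$,
$$\int_{\mathbb T}\mu[Kh-\eta_1f]\,dx\le p(v)(K\epsilon_\ell-\eta_1M)+2K\epsilon_\ell+2\eta_1\iint|w|f\,dx\,dw\le C_1\eta_1,$$
where $C_1$ depends only on $R$.

**Step 3.** The term $A_0$ provides damping. Let $\bar v$ be the conserved mean velocity, and set
$$\psi(w)=a(w-\bar v),\qquad\bar\psi(t)=\frac1M\iint\psi f\,dx\,dw,\qquad A_0=\eta_2\,\Sigma*\!\int(\bar\psi-\psi)f\,dw .$$
By (3.5), $|\partial_t\bar\psi|\le Ce$. Both $\psi-\bar\psi$ and $w_1-\bar v_1$ have mean zero with respect to $f$, so
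$$\iint(v_1-w_1)(\bar\psi-\psi)f\,dx\,dw=\iint p(w-\bar v)f\,dx\,dw\ge c_1>0 .$$
The lower bound holds because (3.1) prevents the mass from concentrating near the plane $w_1=\bar v_1$ or escaping to infinity. Now (3.6) gives
$$XA_0\le2\eta_2\nu-c_1\eta_2+Ce.$$

Choose $\eta_2$ small, then $\eta_1\le\min(\eta_2,\,c_1\eta_2/(2C_1))$, and then $\ell$ large. Then (2) holds. By (3.4), so does (3), with $\zeta=Ce-c_1\eta_2/2$. ∎

## 4. Uniform upper bounds

The main estimate of the paper is the following.

**Proposition 4.1.** *If $k_0$ is large enough, depending only on $b$, then $\sup_{[0,T]}\|f(t)\|_{k_0}\le C(b,R)$.*

We first prove an $L^2$ bound, and then the pointwise bound. Both use the same setting.

Let $k\ge7$ and $m=\langle v\rangle^k$. Let $0<\varepsilon<1$, and let $r_0\le\varepsilon/2$ satisfy $(2/\varepsilon)^kr_0^{k-6}\le1$. Take $h,A,\ell,\zeta$ from Proposition 3.1. Each proof uses one more small parameter $\delta$, and the parameters are fixed in the order
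$$k,\quad\varepsilon,\quad r_0,\quad\delta,\quad K,\quad\eta .$$
In the estimates of the collision term, the constants $C$ do not depend on $\delta,K,\eta,\ell$.

Put $\omega=e^Am$ and $G=\omega f$. By (2.2),
$$XG=G\,XA+\omega Q(f,f),\qquad\omega Q(f,f)=\int\big[\omega f(u)f'-f(u)G\big]d\varpi+S\nu G. \tag{4.1}$$
Inside $\Omega_3$ we single out the grazing and the wide-angle collisions:
$$\Omega_{\rm g}=\Omega_3\cap\{r<r_0,\ |z|\le\varepsilon\langle v\rangle\},\qquad\Omega_{\rm w}=\Omega_3\cap\{r\ge r_0\}.$$
On the rest of $\Omega_3$ we have $|y|\ge\varepsilon\langle v\rangle/r\ge2\langle v\rangle$. There $\langle u\rangle\ge|y|/2$, and so $m/m(u)\le(2r/\varepsilon)^k\le r^6$.

Let $\Theta=|A'-A|+\min(\varepsilon,|z|/\langle v\rangle)$. Since $|A|\le1/4$, Lemma 2.3 gives
$$\omega f(u)f'\le\begin{cases}(1-q_k+r+C_k\Theta)\,f(u)G'&\text{on }\Omega_1,\\ (1+C_k\Theta)\,f(u)G'&\text{on }\Omega_{\rm g},\\ C_k\,f(u)G'&\text{on }\Omega_{\rm w},\\ 4r^6\,G(u)f'&\text{elsewhere.}\end{cases}\tag{4.2}$$
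We have $\Theta\le2\eta+\varepsilon$. By (3.2) and (2.3),
$$\int f(u)\,\Theta\,d\varpi\le C_b\,\nu_s\Big(\int\frac{|\Gamma(w)|}{|v-w|^{2s}}\,dw+\frac{\varepsilon^{1-2s}}{\langle v\rangle^{2s}}\Big). \tag{4.3}$$

**Lemma 4.2.** *There is $k_1\ge7$, depending only on $b$, such that if $k_0\ge k_1+2$, then $\|\langle v\rangle^{k_1}f(t)\|_{L^2_{x,v}}\le C(b,R)$ on $[0,T]$.*

*Proof.* **Step 1.** Fix $(t,x)$. By symmetry and (2.1),
$$\iint f(u)G(G'-G)=-\frac12\mathcal E(G)-\frac S2\int\nu G^2dv .$$
The same tools and Young's inequality give
$$\iint r f(u)GG'+\iint r^6f'\,G(u)\,G\le C_b\int\nu G^2dv .$$
From $GG'\le2G^2+(G'-G)^2$, (4.3) and Lemma 2.1 we get
$$\iint f(u)\,\Theta\,GG'\le C_b(\eta+\varepsilon^{1-2s})\,\mathcal E_1(G).$$
Put
$$J=\iint_{\Omega_1^c\cap\{r\ge r_0\}}f(u)GG'.$$
Then (4.1) and (4.2) imply
$$\begin{aligned}\int G\,\omega Q(f,f)\,dv\le{}&-\frac12\mathcal E(G)-\iint_{\Omega_1}q_kf(u)GG'+C_b\int\nu G^2dv\\&+C_k(\eta+\varepsilon^{1-2s})\mathcal E_1(G)+C_kJ .\end{aligned}$$

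Multiply the inequality $G^2\le(G'-G)^2+2GG'$ by $q_k\le1$ on $\Omega_1$, and by $\mathbf 1_{r\ge r_0}$ on $\Omega_1^c$. For fixed $v$, membership of $\Omega_1$ depends only on $u$. So, if $r_0$ is small enough that $I(\mathbf 1_{r\ge r_0})\ge I(q_k)$, then (2.1) gives
$$I(q_k)\int\nu G^2dv\le\mathcal E(G)+2\iint_{\Omega_1}q_kf(u)GG'+2J .$$
Fix $k=k_1$ with $I(q_k)\ge4C_b+1$, then $\varepsilon$ small, then $r_0$. For all small $\eta$ we obtain
$$\int G\,\omega Q(f,f)\,dv\le-\frac18\mathcal E_1(G)+CJ. \tag{4.4}$$

**Step 2.** We claim that, for $0<\delta<1$,
$$J\le C\delta\int\nu G^2dv+C\delta^{-5}\int\mu[h]\,G^2dv+C\ell N. \tag{4.5}$$
Write $f(u)=(f-h)(u)+h(u)$. By Lemma 2.3(4), $(f-h)(u)\,GG'\le C\ell ff'$ outside $\Omega_1$. This part contributes at most $C\ell N$.

For the part with $h(u)$ and $|a(y)|\ge\delta^2$, use $GG'\le\delta G'^2+\delta^{-1}G^2$ and $|y|\le\delta^{-4}p(y)$. This gives the first two terms of (4.5).

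Where $|a(y)|<\delta^2$, use $GG'\le\delta G^2+\delta^{-1}G'^2$ instead. By symmetry,
$$\iint_{r\ge r_0,\ |a(y)|<\delta^2}f(u)G'^2=\iint_{r\ge r_0,\ |a(y)|<\delta^2}f_*G^2\le C\delta^2\int\nu G^2dv .$$
Indeed, for fixed $v,v_*$ and $\hat y=y/|y|$ we have $d\sigma=4\cos(\theta/2)\,d\hat y$, and the band $|\hat y_1|<\delta^2$ has area $4\pi\delta^2$. This proves (4.5).

**Step 3.** Insert (4.5) in (4.4), and fix $\delta$ small and then $K$ large. We get
$$\int G\,\omega Q(f,f)\,dv\le\int\Big(-\frac\nu{16}+K\mu[h]\Big)G^2dv+C\ell N .$$
Now fix $\eta\le1/16$ small enough for (4.4). By (4.1) and Proposition 3.1(3),
$$\frac12\frac d{dt}\|G\|_{L^2}^2\le\zeta(t)\|G\|_{L^2}^2+C\ell\int_{\mathbb T}N\,dx .$$
Gronwall's lemma gives
$$\|G(t)\|_{L^2}^2\le C+C\int_0^te^{-c(t-t')}\int_{\mathbb T}N\,dx\,dt',$$
which is bounded by Lemma 3.2. ∎

*Proof of Proposition 4.1.* We choose the parameters anew, with $k=k_0\ge k_1+2$. The function $F(t)=\max_{x,v}G(t,x,v)$ is Lipschitz. For almost every $t$, its derivative equals $XG$ at a maximum point $(x,v)$. We work at such a point.

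**Step 1: the negative terms.** By (4.1), (4.2) and (2.1),
$$\omega Q(f,f)\le F\Big(C_b\nu-\mathcal D+C_k\int f(u)\,\Theta\,d\varpi\Big)+C_k\int_{\Omega_{\rm w}}f(u)G'\,d\varpi, \tag{4.6}$$
where
$$\mathcal D=\int_{\Omega_1}q_kf(u)\,d\varpi+\int_{(\Omega_1\cup\Omega_{\rm g})^c}f(u)\,d\varpi .$$

If $\langle u\rangle\le\lambda\langle v\rangle$, the angular integral in $\mathcal D$ is $I(q_k)$, and $|y|\le2\langle v\rangle$. For the other $u$, it covers all $r>\min(r_0,\langle v\rangle/|y|)$, so it is at least $c_b\big(r_0^{-2s}+(|y|/\langle v\rangle)^{2s}\big)$. Thus we can fix $k_0$, depending only on $b$, so that for all small $r_0$
$$C_b\nu-\mathcal D\le-\nu-c_b\langle v\rangle^{-2s}\nu_s. \tag{4.7}$$

**Step 2: the commutator with the weight.** Lemma 4.2 and Proposition 3.1(2) give $\|\langle w\rangle\Gamma\|_{L^2_w}\le CK$. Also
$$\Big(\frac{\langle v\rangle}{|v-w|}\Big)^{2s}\le1+\frac{\langle w\rangle}{|v-w|}.$$
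We split the integral at $|v-w|=\eta^{2/3}$, using the $L^2$ bound inside and the $L^1$ bound outside. This gives
$$\int\Big(\frac{\langle v\rangle}{|v-w|}\Big)^{2s}|\Gamma|\,dw\le CK\eta^{1/3}.$$
By (4.3),
$$C_k\int f(u)\,\Theta\,d\varpi\le\big(C_k\varepsilon^{1-2s}+CK\eta^{1/3}\big)\langle v\rangle^{-2s}\nu_s. \tag{4.8}$$
Fix $\varepsilon$ with $C_k\varepsilon^{1-2s}\le c_b/2$, and then fix $r_0$.

**Step 3: wide angles.** On $\Omega_{\rm w}$ we have $\langle v'\rangle\le C\langle u\rangle$ and $\langle u\rangle\le\langle v\rangle+|z|/r_0\le C\langle v'\rangle$. Hence $f(u)G'\asymp G(u)f'$. At any velocity where $f\ge2h$, Proposition 3.1(1) gives $G\le4\ell$. Therefore
$$f(u)G'\le C\ell\big(f(u)+f'\big)+CF\min\big(h(u),h'\big)\qquad\text{on }\Omega_{\rm w}.$$

Let $\delta\le1/2$. Where $|a(y)|\ge\delta$ we bound the minimum by $h(u)$, and where $|a(z)|\ge\delta$ we bound it by $h'$. By (2.1), both integrals are at most $C\delta^{-2}\mu[h]$.

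For the remaining collisions, fix $y$ with $|a(y)|<\delta$. Then $a(z)=\sqrt{1-a(y)^2}\,\cos\varphi$, where $\varphi$ is a polar angle of $z$ in the plane $y^\perp$. So the condition $|a(z)|<\delta$ selects a fraction $O(\delta)$ of the directions. Altogether,
$$\int_{\Omega_{\rm w}}f(u)G'\,d\varpi\le C\ell\nu+CF\big(\delta\nu+\delta^{-2}\mu[h]\big). \tag{4.9}$$

**Step 4: conclusion.** Fix $\delta$ small, then $K$ large, and then $\eta$ with $CK\eta^{1/3}\le c_b/2$. By (4.6)–(4.9),
$$\omega Q(f,f)\le\Big(-\frac\nu2+K\mu[h]\Big)F+C_2\ell\nu .$$
Since $\eta\le1/4$, Proposition 3.1(3) gives $dF/dt\le\zeta F$ at almost every time when $F\ge4C_2\ell$. The integrals of $\zeta$ over intervals are bounded above. Hence $F(t)\le C\max(F(0),4C_2\ell)$. ∎

## 5. Lower bounds

We now exclude vacuum. Henderson, Snelson and Tarfulea [HST] obtained lower bounds from a pointwise lower bound on a ball at the initial time. We need a bound that uses only the total mass.

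**Proposition 5.1.** *For $R,\tau>0$ there is $c>0$ with the following property. Every regular solution on $[0,\tau]$ with $\sup_t\|f(t)\|_{10}\le R$ and total mass at least $1/R$ satisfies $f(\tau,x,v)\ge c$ for all $x\in\mathbb T$ and $|v|\le1$.*

Let $g_\delta=\delta/(\delta+f)$. By convexity and (2.2), $Xg_\delta\le Q(f,g_\delta)$. Let $\phi(v)\ge0$ be Lipschitz with compact support. If $\phi'\ne\phi$, then $\langle v\rangle\le C_\phi\langle v_*\rangle$, because $|v-v_*|\le\sqrt2|v'-v_*|$. Since $I(r)<\infty$,
$$\int\phi\,Xg_\delta\,dv\le\iint f_*\,g_\delta\,(\phi'-\phi)\le C_\phi\Big(\int\langle v\rangle^6f\,dv\Big)\Big(\int\langle v\rangle^{-4}g_\delta\,dv\Big). \tag{5.1}$$

We also use the partial gain term $P(\varphi)=\int_{r\ge1/2}\varphi(u)\varphi'\,d\varpi$. By (2.1),
$$|P(\varphi_1)-P(\varphi_2)|\le C_b\,\nu\big[|\varphi_1-\varphi_2|\big]\qquad\text{if }0\le\varphi_1,\varphi_2\le1. \tag{5.2}$$

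The first step is positivity in measure, for which we follow arguments of [AV] and [L].

**Lemma 5.2.** *As $\delta\to0$, the integral $\int_0^\tau\iint\langle v\rangle^{-4}g_\delta\,dx\,dv\,dt$ tends to $0$, uniformly over the solutions in Proposition 5.1.*

*Proof.* Since $g_\delta$ is monotone in $\delta$, it suffices to show that any sequence $f_n$ of such solutions has a subsequence converging almost everywhere to a positive function.

**Step 1.** The functions $f_n$ are bounded in $L^2$. The $Xf_n$ are bounded in $L^2_{t,x}H_v^{-3}$, because $|\int\phi\,Q(f_n,f_n)\,dv|\le C\|\nabla\phi\|_{L^\infty}$. Under these two conditions, the averaging lemma [DL] says that velocity averages are compact in $L^2_{\rm loc}$. So each fixed mollification of $f_n$ in $v$ is compact in $L^1$.

At points $(t,x)$ where $\int f_n\,dv\ge\varepsilon$, [ADVW, Theorem 1] gives
$$\|\sqrt{f_n}\|^2_{H^s(|v|<L)}\le C_{\varepsilon,L,R}(1+D_n),$$
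where $D_n$ is the entropy dissipation of $f_n$. The other points carry a total mass at most $\varepsilon\tau$. By (3.1), the mollifications therefore approximate $f_n$ in $L^1$ uniformly in $n$. Hence a subsequence converges in $L^1$ and almost everywhere to some $f$.

**Step 2.** By Fatou's lemma, $f$ has finite entropy dissipation for almost every $(t,x)$. Fix such a point, and suppose that $V=\{v:f>0\}$ has positive measure. Finite dissipation implies that $V$ contains almost every point where $P(\mathbf 1_V)>0$.

Take a bounded subset $V_0\subset V$ of positive measure. The function $P(\mathbf 1_{V_0})$ has positive integral, and it is continuous by (5.2) applied to translates. So $V$ contains a ball, up to a null set.

If $B$ is a ball, then $P(\mathbf 1_B)>0$ on the concentric open ball of $\sqrt2$ times the radius. To see this, take $v_*$ near the centre and $r$ near $1$. By iteration, $V$ has full measure. Thus $\mathbf 1_{f=0}=\mathbf 1_Z(t,x)$ almost everywhere, where $Z=\{\int f\,dv=0\}$.

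**Step 3.** In (5.1), let $n\to\infty$ and then $\delta\to0$. The right side tends to a multiple of $\mathbf 1_Z\int\langle v\rangle^6f\,dv=0$. Varying $\phi$, we get $(\partial_t+\xi\partial_x)\mathbf 1_Z\le0$ in distributions, for every real $\xi$. Hence $\partial_x\mathbf 1_Z=0$. The total mass is at least $1/R$ for almost every $t$, so $Z$ is a null set. ∎

*Proof of Proposition 5.1.* Let $\eta>0$. By Lemma 5.2 we can fix $\delta$ so that, with $g=g_\delta$,
$$\int_0^\tau j(t)\,dt\le\eta,\qquad j(t)=\iint\langle v\rangle^{-4}g\,dx\,dv .$$
Constants below depend only on $b,R,\tau$. We write $B_L=\{|v|<L\}$.

Take $\psi\in C_0^\infty(B_4)$ with $0\le\psi\le1$ and $\psi=1$ on $B_3$. The quantity $\iint\psi g\,dx\,dv$ is at most $Cj$. By (5.1), so is its time derivative. Hence it is at most $C\eta$ on $[\tau/2,\tau]$.

For $t\ge\tau/2$ and $|v|\le2$, define
$$U(t,x,v)=\iint\big[3-\Sigma(x-\tilde x)(v_1-w_1)\big]\psi(w)\,g(t,\tilde x,w)\,d\tilde x\,dw .$$
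The bracket is nonnegative. So (3.6) and (5.1) give
$$U\ge0,\qquad U+|\nabla_vU|\le C\eta,\qquad XU\le-\int(v_1-w_1)^2\psi g\,dw+Cj .$$

We have $f\ge\delta(1-g)\mathbf 1_{B_3}$, and $P(\mathbf 1_{B_3})\ge2c_3>0$ on $B_2$. Apply (5.2), and split off a thin slab around $w_1=v_1$. For $|v|\le2$ this gives
$$\begin{aligned}\delta^{-2}P(f)&\ge2c_3-C\int_{B_3}g\,dw\ge c_3-C_3\int(v_1-w_1)^2\psi g\,dw\\&\ge c_3+C_3XU-Cj.\end{aligned} \tag{5.3}$$

Let $t_0\in[\tau/2,\tau)$, and take $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Consider the barrier
$$\underline f=\delta^2\Big[\chi(v)\big(c_3(t-t_0)+C_3U\big)-C_4\eta-C_4\int_{t_0}^t\big(j(t')+t'-t_0+\eta\big)dt'\Big].$$
For $C_4$ large, $\underline f<0$ when $t=t_0$ or $|v|\ge2$.

Suppose that $f$ touches $\underline f$ at a first time. At the contact point, $Xf\le X\underline f$ and $f'-f\ge\underline f'-\underline f$. Splitting (2.2) at $r=1/2$, we get
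$$Xf\ge P(f)-C\underline f-C\|\nabla_v\underline f(t)\|_{L^\infty}\ge\chi P(f)-C\delta^2(t-t_0+\eta).$$
On the other hand, (5.3) gives
$$X\underline f\le\chi P(f)+\delta^2\big[Cj-C_4(j+t-t_0+\eta)\big].$$
This is a contradiction for $C_4$ large. Hence, for $|v|\le1$,
$$f(\tau,x,v)\ge\delta^2\big[c_3(\tau-t_0)-C_4(\tau-t_0)^2-C\eta\big].$$
It remains to choose $\tau-t_0$ small, and then $\eta$ small. ∎

## 6. Global regularity and the smoothing effect

We use the following theorem of Imbert and Silvestre, specialized to our kernel. It applies because $\gamma=1>0$ and $\gamma+2s\le2$. A regular solution is regarded as a periodic solution in three space variables.

**Theorem 6.1** ([IS, Theorem 1.2 and §1.1.1]). *Let $f$ be a regular solution on $(0,T)$, $T\le\infty$, such that for all $(t,x)$*
$$0<m_0\le\int f\,dv\le M_0,\qquad\int|v|^2f\,dv\le E_0,\qquad\int f\log f\,dv\le H_0 .$$
*Then $\sup_{\tau\le t<T}\|\partial^\beta_{t,x,v}f(t)\|_k$ is bounded in terms of $\tau,\beta,k,b,m_0,M_0,E_0,H_0$. If $T=\infty$, the theorem of Desvillettes and Villani [DV] applies, and $f(t)$ converges in $L^1$ to its equilibrium Maxwellian faster than any power of $1/t$.*

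We also need local existence in $\mathcal S$. See [LLX] for local well-posedness with hard potentials, and [GHS] for short-time weighted bounds. We prove the exact statement required.

**Proposition 6.2.** *For nonnegative $f_0\in\mathcal S$ there is a regular solution on some $[0,T]$, with $T$ bounded below in terms of finitely many norms $\|\partial^\beta f_0\|_k$. Two regular solutions with the same datum coincide.*

Fix $\alpha\in(2s,1)$, put $k^*=(k+2)/(1-\alpha)$, and define
$$|g|_k=\|g\|_{k+2}+\sup_{0<|z|\le1}|z|^{-\alpha}\|g(\cdot+z)-g\|_{k+2},$$
where the translation acts on $v$. By interpolation,
$$|g|_k\le C\big(\|g\|_{k^*}+\|\nabla_vg\|_0\big). \tag{6.1}$$
For $n\le\infty$, let $Q_n$ be the first integral in (2.2) restricted to $|y|\le n$ and $r\ge1/n$. Let $\nu_n[\varphi]$ be the integral $\nu[\varphi]$ restricted to $|v-w|\le n$.

**Lemma 6.3.** *There are $k_2,n_0$ such that the following estimates hold for $k\ge k_2$, uniformly in $n_0\le n\le\infty$. First,*
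$$\|Q_n(f,g)\|_k\le C\|f\|_{k+1}|g|_k. \tag{6.2}$$
*Next, let $f\ge0$. At a point where $m\phi=\|\phi\|_k$,*
$$m\big(Q_n(f,\phi)+Q_n(\phi,f)\big)\le C|f|_k\|\phi\|_k. \tag{6.3}$$
*At a point where $mf=\|f\|_k$,*
$$mQ_n(f,f)\le C\|f\|_6\|f\|_k. \tag{6.4}$$

*Proof.* Write $Q_n=Q^\sharp+Q^\flat$, where $Q^\sharp(f,g)$ is the truncated integral of $f(u)g'$ over $\Omega_2$. Lemma 2.3(2) and (2.1) give
$$m|Q^\sharp(f,g)|\le\min\big\{2I(r^2)\,\|f\|_k\,\nu_n[|g|],\ \ C\|f\|_{k+1}\|g\|_6\big\}. \tag{6.5}$$

Considering $|z|\le1$ and $|z|>1$ separately, we find
$$m\,\big|g'\mathbf 1_{\Omega_2^c}-(1+r^2)^{-2}g\big|\le C|g|_k\langle v\rangle^{-2}\big(|z|^\alpha+r^2\big).$$
Hence
$$m|Q^\flat(f,g)|\le C\|f\|_6|g|_k. \tag{6.6}$$

Now let $f\ge0$, and consider a point where $m\phi=\|\phi\|_k$. By Lemma 2.3, the integrand of $mQ^\flat(f,\phi)$ is at most

- $(3r-q_k)f(u)\|\phi\|_k$ on $\Omega_1$,
- $0$ on $\Omega_2$,
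- $Cr\langle u\rangle f(u)\|\phi\|_k$ on $\Omega_3$.

For $k$ and $n$ large, $I\big((q_k-3r)\mathbf 1_{r\ge1/n}\big)\ge2I(r^2)$. Outside $\Omega_1$ we have $|y|\le C\langle u\rangle$. Therefore
$$mQ^\flat(f,\phi)\le\big(-2I(r^2)\,\nu_n[f]+C\|f\|_6\big)\|\phi\|_k .$$
By (6.5), the negative term absorbs $mQ^\sharp(\phi,f)$. Taking $\phi=f$ gives (6.4). The two remaining terms of (6.3), as well as (6.2), are covered by (6.5) and (6.6). ∎

*Proof of Proposition 6.2.* For finite $n$, the bilinear operator $Q_n$ commutes with translations and satisfies $\|Q_n(f,g)\|_k\le C_{n,k}\|f\|_0\|g\|_k$. It is a positive gain term minus a multiple of $\nu_n[f]g$. So Picard iteration gives a nonnegative solution of $Xf=Q_n(f,f)$, which stays in $\mathcal S$ as long as it is bounded.

Let $Y=\|f\|_{k_2^*}+\|\nabla_{x,v}f\|_{k_2}$. Apply (6.4) to $f$, and (6.3) to plus and minus its first derivatives, at maximum points. With (6.1) this gives $dY/dt\le C(1+Y)Y$. So $Y$ is bounded on an interval $[0,T]$ that depends only on $Y(0)$. By (6.4) and (6.1), all the norms $\|f\|_k$ and $|f|_k$ are then bounded on $[0,T]$.

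Suppose that all derivatives of order less than $i$ are bounded in all weights, and let $Y_i=\max_{|\beta|=i}\|\partial^\beta f\|_k$. In the equation for $\partial^\beta f$, the two extreme Leibniz terms are covered by (6.3). By (6.2) and (6.1), the other Leibniz terms are $O(1+Y_i)$. So is $[X,\partial^\beta]f$. Thus $dY_i/dt\le C(1+Y_i)$.

These bounds are uniform in $n$. By the Arzelà–Ascoli theorem, a subsequence converges to a solution of (1.1), which is smooth in $t$ by the equation and (6.2).

Finally, the difference $\phi$ of two regular solutions satisfies $X\phi=Q(\bar f,\phi)+Q(\phi,\bar f)$, where $\bar f\ge0$ is their average. Uniqueness follows from (6.3), applied to $\pm\phi$, and Gronwall's lemma. ∎

*Proof of Theorem 1.1.* We may assume $f_0\not\equiv0$, so that (1.3) holds for some $R$. Let $[0,T^*)$ be the maximal interval of existence, and let $0<\tau<T^*$.

Proposition 4.1 bounds $\|f(t)\|_{k_0}$ on $[0,T^*)$. Hence the mass, energy and entropy densities are bounded above. Proposition 5.1, applied on the intervals $[t-\tau/2,t]$, bounds the density from below on $[\tau/2,T^*)$. Theorem 6.1 now shows that $f(t)$ is bounded in $\mathcal S$ on $[\tau,T^*)$. By Proposition 6.2, $T^*=\infty$ and the solution is unique.

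The same argument, for each $\tau>0$, gives (1.4) with constants depending on $f_0$ only through $R$. ∎

*Proof of Theorem 1.2.* Choose nonnegative $f_{0,n}\in\mathcal S$ converging to $f_0$ in $L^1$ and satisfying (1.3) with $2R$ in place of $R$. The corresponding solutions $f_n$ satisfy (1.4) uniformly. A subsequence converges, locally uniformly in $t>0$ with values in $\mathcal S$, to a regular solution $f$ on $(0,\infty)$. It satisfies (1.4) and has the mass, momentum and energy of $f_0$.

For every test function $\phi(x,v)$, the uniform bound on $\|f_n\|_{k_0}$ gives
$$\Big|\frac d{dt}\iint f_n\phi\,dx\,dv\Big|\le C_\phi,\qquad\frac d{dt}\|f_n\|_{L^2}^2\le S\iint\nu[f_n]f_n^2\,dx\,dv\le C .$$
Hence, as $t\to0$, $f(t)$ converges weakly to $f_0$ and $\limsup\|f(t)\|_{L^2}\le\|f_0\|_{L^2}$. So the convergence is strong in $L^2$. By the uniform decay in $v$, it also holds in $L^1$.

Convergence to the Maxwellian follows from the last part of Theorem 6.1, and interpolation with (1.4) upgrades it to $\mathcal S$. ∎
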